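\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{thmA}{Theorem}
\newtheorem{corA}[thmA]{Corollary}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathrm{A}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\VA}{\mathrm{VA}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\Sf}{\mathcal{S}^{f}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
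\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\title{Artin groups and virtual Artin groups\\ have finite asymptotic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that every finitely generated Artin group, and every virtual Artin group, has finite asymptotic dimension. In particular, these groups are exact and satisfy the coarse Baum--Connes conjecture.

\noindent The main tool is a substitute for a non-positively curved Deligne complex. We make every Artin group act on a Kac--Moody building over a field of rational functions, and we show that a subgroup has bounded orbits if and only if it lies in a parabolic subgroup of spherical type.
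\end{abstract}

\section{Introduction}

Let $\Gamma$ be a \emph{Coxeter graph}, that is, a finite simplicial graph with vertex set $S$ whose edges $\{s,t\}$ carry integer labels $m_{s,t}\geq 2$. For distinct non-adjacent vertices we put $m_{s,t}=\infty$. The \emph{Artin group} $\A[\Gamma]$ has a generator $\sigma_s$ for each vertex, and a relation $\sigma_s\sigma_t\sigma_s\cdots=\sigma_t\sigma_s\sigma_t\cdots$, with $m_{s,t}$ letters on each side, for each edge. Making the generators involutions gives the \emph{Coxeter group} $\W[\Gamma]$. A subset $T\subseteq S$ is \emph{spherical} if it generates a finite subgroup $\W_T$ of $\W[\Gamma]$, and $\Sf$ denotes the set of such subsets. The conjugates of the subgroups $\A_T=\langle\sigma_t\mid t\in T\rangle$, for $T\in\Sf$, are the \emph{spherical parabolic subgroups} of $\A[\Gamma]$.

Bellingeri, Paris and Thiel \cite{BPT} attached a third group to $\Gamma$, the \emph{virtual Artin group} $\VA[\Gamma]$. It is generated by a copy of $\A[\Gamma]$ and a copy of $\W[\Gamma]$, and in type $A$ it is the virtual braid group. They showed that $\VA[\Gamma]\cong \A[\hG]\rtimes \W[\Gamma]$, where $\hG$ is a labelled graph, usually infinite, on the roots of $\W[\Gamma]$.

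\medskip
A guiding principle in the study of these groups is that questions about the whole group should reduce to its spherical parabolic subgroups, through an action on a non-positively curved space. The classical candidate is the Deligne complex of Charney and Davis \cite{CD}. Gavazzi and Martin \cite{GM} built its virtual counterpart, proved it to be CAT(0) for locally reducible graphs, and computed in this way the virtual cohomological dimension of the corresponding groups. Recent preprints of OpenAI prove the $K(\pi,1)$-conjecture \cite{OAI1} and the parabolic intersection conjecture \cite{OAI3} for all Artin groups. Another one gives an Artin group with no geometric action on a CAT(0) space \cite{OAI2}.

Much less is known about the large-scale geometry of a general Artin group. A basic invariant here is Gromov's \emph{asymptotic dimension}. It is finite for Coxeter groups \cite{DJ}. Among Artin groups, it is known to be finite for right-angled groups (see \cite{Dra}), for the types $A_n$, $B_n$, $\widetilde A_n$, $\widetilde C_n$ \cite{BF}, for those that embed in mapping class groups \cite{BBF}, and in extra-large type \cite{HMS,BHS}; see \cite{Tse} for further cases and bounds. The weaker property of exactness is also known in spherical type, by linearity \cite{CW,GHW}, and for two-dimensional groups of hyperbolic type \cite{HH}. To our knowledge, both properties were open in general, for instance in type $\widetilde E_8$. Our main result is the following.

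\begin{thmA}[see Corollary~\ref{cor-artin} and Theorem~\ref{thm-virtual}]\label{thmA}
For every Coxeter graph $\Gamma$, the groups $\A[\Gamma]$ and $\VA[\Gamma]$ have finite asymptotic dimension.
\end{thmA}

By \cite{HR,Oza,Yu,Higson}, this has the following consequences.

\begin{corA}
For every Coxeter graph $\Gamma$, the groups $\A[\Gamma]$ and $\VA[\Gamma]$ are exact. They embed coarsely in Hilbert space and satisfy the coarse Baum--Connes conjecture, and their Baum--Connes assembly maps with coefficients are injective.
\end{corA}

We do not use the Deligne complex, and we make no claim about its curvature. In its place we use a building, since all buildings have finite asymptotic dimension \cite{DyS}.

\begin{thmA}[see Subsection~\ref{subs-building}]\label{thmC}
For every Coxeter graph $\Gamma$, there is a building $\cB$ of finite rank and a type-preserving action of $\A[\Gamma]$ on $\cB$ with the following property. A subgroup of $\A[\Gamma]$ has bounded orbits if and only if it is contained in a spherical parabolic subgroup.
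\end{thmA}

The building is that of a Kac--Moody group over a field $\KK$ of rational functions in infinitely many variables. The Artin group acts non-trivially on $\KK$, so we obtain a semilinear representation and not a linear one. The technical heart of the article is Theorem~\ref{thm-key}. It says that, in this representation, the stabiliser of a non-zero finite-dimensional subspace always lies in a spherical parabolic subgroup.

\medskip
\noindent\textbf{Earlier ideas.} No result of \cite{OAI1,OAI3} is used, but Section~\ref{sec-connected} owes its general plan to these articles. They sort an object into layers, define a height from the highest layer, and lower paths inside spherical cosets, with particular care for ties. Their objects are complexes over a zigzag algebra, while ours are arbitrary polynomials. Our action is a commutative analogue of the braid symmetries of bosonic extensions \cite{KKOP}, and is close to the braid group action on dual Poisson--Lie groups \cite{DKP}. The functions of Section~\ref{sec-degree} are modelled on the support functions of Mirkovi\'c--Vilonen polytopes \cite{BKT}. Passing to a leading term at a canonical minimum goes back to Kempf \cite{Kem}. The reduction to labels $2$ and $3$ follows \cite{Cri,Par,HL}, and buildings were used to study the coarse geometry of linear groups in \cite{GTY}.

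\medskip
\noindent\textbf{Strategy and structure of the article.} Section~\ref{sec-prelim} fixes notation. In Section~\ref{sec-action} we construct the action, state Theorem~\ref{thm-key}, and deduce Theorem~\ref{thmC} from it.

The next three sections prove Theorem~\ref{thm-key}. A subspace is encoded by a polynomial $\varphi$ in a sequence of variables $(u_j)_{j\in\ZZ}$, and each $g\in\A[\Gamma]$ gives a new system of coordinates. In Section~\ref{sec-degree} we measure the degree of $\varphi$ in its last variable by a convex function on the Tits cone. In Section~\ref{sec-connected} we show that the elements $g$ for which this function has the best possible minimum form a connected subset of the Cayley graph. In Section~\ref{sec-key} we conclude that the leading coefficients of $\varphi$ span a new invariant subspace, which involves fewer variables. When this process stops, we find an invariant spherical coset.

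Section~\ref{sec-asdim} contains the proof of Theorem~\ref{thmA}.

\section{Preliminaries}\label{sec-prelim}

We write $\A=\A[\Gamma]$ and $\W=\W[\Gamma]$. A \emph{path} in a subset of $\A$ is a path in the Cayley graph, whose edges are the pairs $\{g,g\sigma_s\}$. By \cite{Lek}, the generators in a full subgraph generate the Artin group of that subgraph. Let $T\in\Sf$. By \cite{BS}, any two elements $a,b$ of the positive monoid $\A_T^+\subset\A_T$ have a least common right multiple $a\vee b$, and every element of $\A_T$ has the form $a^{-1}b$. For $s\neq t$ in $T$, the element $\sigma_s\vee\sigma_t$ is either side of the defining relation.

\subsection{Unfolding a Coxeter graph}

For each pair $e=\{s,t\}$ of distinct vertices, define a graph $Y_e$ with a positive function $\lambda_e$ on its vertices. If $m=m_{s,t}$ is finite, $Y_e$ is the path with vertices $1,\dots,m-1$, and $\lambda_e(k)=\sin(k\pi/m)$. Otherwise $Y_e$ is a triangle and $\lambda_e=1$. Let $Y$ be the product of the vertex sets of the $Y_e$, and set
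\[
I=S\times Y,\qquad I_s=\{s\}\times Y,\qquad \lambda_{(s,y)}=\textstyle\prod_e\lambda_e(y_e).
\]
Write $(s,y)\sim(t,y')$ if $s\neq t$, the coordinates of $y$ and $y'$ at $\{s,t\}$ are adjacent, and all their other coordinates agree. Then
\begin{equation}\label{eq-PF}
\sum_{j\in I_t,\ j\sim i}\lambda_j=2\cos(\pi/m_{s,t})\,\lambda_i\qquad (i\in I_s,\ t\neq s).
\end{equation}
Let $\tG$ be the complete graph on $I$, with label $3$ if $i\sim j$ and label $2$ otherwise. We denote the generators of $\W[\tG]$ by $r_i$, and we put $\tilde s=\prod_{i\in I_s}r_i$, a product of commuting reflections.

If $m=m_{s,t}$ is finite, then $(I_s\cup I_t,\sim)$ is a disjoint union of Dynkin diagrams of type $A_{m-1}$. Both alternating products of $m$ factors $\tilde s,\tilde t$ then give reduced words for the longest element of $\W[\tG]_{I_s\cup I_t}$ \cite[V, \S6, Ex.~2]{Bou}. Hence $\sigma_s\mapsto\prod_{i\in I_s}\sigma_i$ defines a homomorphism $\A\to\A[\tG]$.

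Let $o$ be an extra symbol, and let $Q$ be the free abelian group on $\alpha_o$ and the $\alpha_i$, $i\in I$. Set $\langle\alpha_i,\alpha_i\rangle=2$ and $\langle\alpha_o,\alpha_i\rangle=-1$. For $i\neq j$, let $\langle\alpha_j,\alpha_i\rangle$ be $-1$ if $i\sim j$ and $0$ otherwise. The group $\W[\tG]$ acts on $Q$ by $r_i\nu=\nu-\langle\nu,\alpha_i\rangle\alpha_i$.

Let $V$ be the real vector space with basis $\alpha_o$ and $\alpha_s$, $s\in S$, with the symmetric form
\[
\langle\alpha_s,\alpha_s\rangle=2,\quad \langle\alpha_s,\alpha_t\rangle=-2\cos(\pi/m_{s,t}),\quad \langle\alpha_o,\alpha_s\rangle=-\textstyle\sum_{i\in I_s}\lambda_i,\quad\langle\alpha_o,\alpha_o\rangle=0 .
\]
The group $\W$ acts on $V$ by $sv=v-\langle v,\alpha_s\rangle\alpha_s$. Define $p:Q\to V$ by $p\alpha_o=\alpha_o$ and $p\alpha_i=\lambda_i\alpha_s$ for $i\in I_s$. By \eqref{eq-PF},
\begin{equation}\label{eq-pairing}
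\langle p\nu,\alpha_s\rangle=\sum_{i\in I_s}\lambda_i\langle\nu,\alpha_i\rangle,\qquad\text{hence}\qquad p(\tilde s\nu)=s(p\nu).
\end{equation}
For $x\in V^*$ and $\nu\in Q$, we abbreviate $x(p\nu)$ to $x(\nu)$. We put $Q_s=\sum_{i\in I_s}\NN\alpha_i$.

\subsection{The Tits cone}

Let $\alpha_s^\vee=\langle\alpha_s,\cdot\rangle\in V^*$, so that $sx=x-x(\alpha_s)\alpha_s^\vee$. Let $C=\{x\in V^*\mid x(\alpha_s)\geq0\text{ for all }s\in S\}$. We use the following standard facts \cite[V, \S4]{Bou}. The \emph{Tits cone} $\cT=\W C$ is convex, and a segment in $\cT$ crosses finitely many walls. Each $x\in\cT$ can be written $x=wx_0$ for a unique $x_0\in C$. The stabiliser of $x_0$ is $\W_{T(x)}$, where $T(x)=\{s\mid x_0(\alpha_s)=0\}$ is the \emph{type} of $x$.

For a reduced word $w=s_1\cdots s_k$, the element $\ul w=\sigma_{s_1}^{-1}\cdots\sigma_{s_k}^{-1}$ depends only on $w$. For $g\in\A$ and $x=wx_0\in\cT$, put
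\[
R(g,x)=g\,\ul w\,\A_{T(x)} .
\]

\begin{lem}\label{lem-coset}
The coset $R(g,x)$ does not depend on the choice of $w$. If $x(\alpha_s)\geq0$, then $R(g\sigma_s,sx)=R(g,x)$.
\end{lem}

\begin{proof}
If $w$ is minimal in $w\W_{T(x)}$ and $v\in\W_{T(x)}$, then $\ul{wv}=\ul w\,\ul v$. This proves the first claim. For the second, we may assume that $sw$ is longer than $w$. This is automatic if $x(\alpha_s)>0$, and otherwise we are free to replace $w$ by $sw$. Then $\ul{sw}=\sigma_s^{-1}\ul w$.
\end{proof}

Call $z\in V$ \emph{antidominant} if $\langle z,\alpha_s\rangle\leq0$ for all $s\in S$. In that case $wz-z$ is a non-negative combination of the $\alpha_s$ for all $w\in\W$, by induction on length. Let $\cK$ be the polyhedral cone of antidominant vectors with non-negative coordinates. It contains $\alpha_o$. If $T\notin\Sf$, the form is not positive definite on the span of $\{\alpha_t\mid t\in T\}$, so by the Perron--Frobenius theorem
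\begin{equation}\label{eq-nonspherical}
\cK\text{ contains a non-zero vector supported on }T .
\end{equation}
Let $\rho\in V^*$ take the value $1$ on every basis vector, and set
\[
\Omega=\{x\in\cT\mid x(wz)\geq\rho(z)\text{ for all }z\in\cK,\ w\in\W\}.
\]
This set is convex and $\W$-invariant, and $\Omega\cap C=\{x\in C\mid x\geq\rho\text{ on }\cK\}$. So $\Omega\cap C$ is a polyhedron, on which $x(\alpha_o)\geq1$, and it is stable under increasing any coordinate. By \eqref{eq-nonspherical}, every point of $\Omega$ has spherical type.

Finally, for $T\in\Sf$ we set
\[
\St_T=\W_T\cdot\{x\in C\mid T(x)\subseteq T\}=\{x\in V^*\mid x(w\alpha_s)>0\text{ for all }w\in\W_T,\ s\in S\setminus T\}.
\]
This is an open convex neighbourhood of every point of $C$ of type $T$.

\subsection{Asymptotic dimension}

A metric space $X$ satisfies $\asdim X\leq d$ if, for every $R>0$, it has a uniformly bounded cover that splits into $d+1$ families, each consisting of sets pairwise more than $R$ apart. Countable groups carry proper left-invariant metrics. Asymptotic dimension is a coarse invariant, is monotone under inclusion, and is subadditive for products. We also use the following results.

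\begin{itemize}
\item[(D1)] The asymptotic dimension of a countable group is the supremum of those of its finitely generated subgroups, and it is subadditive under group extensions \cite{DrS}.
\item[(D2)] A finite union of subspaces of asymptotic dimension at most $d$ has asymptotic dimension at most $d$. The same holds for an arbitrary union $X=\bigcup X_\alpha$ under two conditions: the $X_\alpha$ embed isometrically in a single space of asymptotic dimension at most $d$, and for every $R$ there is $Y_R\subseteq X$ with $\asdim Y_R\leq d$ such that the sets $X_\alpha\setminus Y_R$ are pairwise more than $R$ apart \cite{BD1}.
\item[(D3)] Let a finitely generated group $G$ act isometrically on $X$, and let $x\in X$. If the sets $\{g\mid \mathrm{dist}(x,gx)\leq R\}$ all have asymptotic dimension at most $d$, then $\asdim G\leq\asdim X+d$ \cite{BD2}.
\item[(D4)] For finitely generated groups, $\asdim (G_1*_HG_2)\leq\max\{\asdim G_1,\asdim G_2,\asdim H+1\}$ \cite{Dra}.
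\item[(D5)] Finitely generated Coxeter groups have finite asymptotic dimension \cite{DJ}. A building, of any thickness, has the same asymptotic dimension as its Coxeter group \cite{DyS}.
\end{itemize}

\section{An action of $\A[\Gamma]$ on a building}\label{sec-action}

\subsection{Sequences of unipotent elements}

Let $\fg$ be the Kac--Moody algebra over $\QQ$ with Cartan matrix $(\langle\alpha_i,\alpha_j\rangle)_{i,j\in I}$ and Chevalley generators $e_i,f_i$; see \cite{Kac}. Let $\fn=\bigoplus_{\beta>0}\fg_\beta$. Let $\theta$ be the Chevalley involution, so that $\theta e_i=-f_i$ and $\theta f_i=-e_i$.

The operators $\dot r_i=\exp(f_i)\exp(-e_i)\exp(f_i)$ act on $\fg$ and on every integrable module, and they satisfy the braid relations \cite{KP}. A reduced word for $w\in\W[\tG]$ therefore gives a well-defined operator $\dot w$. For $w=\tilde s$ we write it $\dot s$. A computation in $\mathrm{SL}_2$ shows that $\dot r_i$ commutes with $\theta$ on $\fg$, and that $\dot r_i\theta e_i=e_i$.

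Let $L$ be the integrable module whose highest weight $\Lambda$ takes the value $1$ on every simple coroot. Fix $r\geq1$ and put $M=L^{\otimes r}$. Let $M^*$ be the full dual of $M$, and $M^\vee$ its graded dual. We give the dual of the weight space $M_{r\Lambda-\nu}$ the degree $r\alpha_o+\nu\in Q$. Viewing $M^\vee$ as an abelian Lie algebra, we obtain $Q$-graded Lie algebras
\[
\fn[0]=M^\vee\rtimes\fn,\qquad \fn[j]=\fn\quad(j\in\ZZ,\ j\neq0).
\]
Their homogeneous components are finite-dimensional, and their degrees are non-zero with non-negative coordinates. For a graded subalgebra, denoted by a gothic letter, the corresponding capital letter denotes the product of its homogeneous components with the Baker--Campbell--Hausdorff group law. Thus $N[0]=M^*\rtimes N$. A \emph{polynomial} on such a group, or on a product of such groups, is a polynomial in finitely many linear coordinates. If a graded Lie algebra is the vector space direct sum of two graded subalgebras, then multiplication from the product of the two subgroups, in either order, is a bijection. It is polynomial and has a polynomial inverse.

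For $w\in\W[\tG]$, let $\fn_w$ be the sum of the $\fg_\beta$ with $\beta>0$ and $w\beta<0$. Let $\fn^w[j]$ be the sum of the remaining components of $\fn[j]$. The map $\dot w$ sends $\fn^w[j]$ onto $\fn^{w^{-1}}[j]$, and $\dot w\theta$ sends $\fn_w$ onto $\fn_{w^{-1}}$.

Put $\cX=\prod_{j\in\ZZ}N[j]$. Given $u=(u_j)\in\cX$ and $i\in I$, write $u_j=b_ja_j$ with $b_j\in N^{r_i}[j]$ and $a_j\in N_{r_i}$, and define
\[
(u\cdot\sigma_i)_j=a_{j-1}\,\dot r_i(b_j).
\]
This is a polynomial bijection of $\cX$ with polynomial inverse.

\begin{lem}\label{lem-formula}
Let $w=r_{i_k}\cdots r_{i_1}$ be reduced, and write $u_j=b_ja_j$ with $b_j\in N^w[j]$ and $a_j\in N_w$. Then
\[
(u\cdot\sigma_{i_1}\cdots\sigma_{i_k})_j=\dot w\theta(a_{j-1})\ \dot w(b_j).
\]
In particular, the maps $\sigma_i$ define a right action of $\A[\tG]$ on $\cX$.
\end{lem}

\begin{proof}
Assume the formula for $w$, and let $w'=r_iw$ be longer than $w$. The root $\gamma=w^{-1}\alpha_i$ is positive. Write $b_j=b_j'a_j'$ with $b_j'\in N^{w'}[j]$ and $a'_j\in\exp\fg_\gamma$. Then $\dot w\theta(a_{j-1})\,\dot w(b'_j)$ lies in $N^{r_i}[j]$, and $\dot w(a'_j)$ lies in $N_{r_i}$. Since $\dot r_i\theta$ is the identity on $N_{r_i}$, applying $\sigma_i$ gives
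\[
\dot w(a'_{j-1})\ \dot w'\theta(a_{j-1})\ \dot w'(b_j')=\dot w'\theta(a'_{j-1}a_{j-1})\ \dot w'(b'_j).
\]
As $u_j=b'_j(a_j'a_j)$ and $a'_ja_j\in N_{w'}$, this is the formula for $w'$. The formula depends only on $w$, so the braid relations hold.
\end{proof}

We let $\A$ act through $\A\to\A[\tG]$. Writing $\fn_s$, $\fn^s[j]$ for $\fn_{\tilde s}$, $\fn^{\tilde s}[j]$, we have $\fn_s=\bigoplus_{i\in I_s}\QQ e_i$ and
\begin{equation}\label{eq-action}
(u\cdot\sigma_s)_j=a_{j-1}\,\dot s(b_j),\qquad u_j=b_ja_j,\quad b_j\in N^s[j],\quad a_j\in N_s .
\end{equation}
The ideal $\fn^s[j]$ is an integrable module for the commuting copies of $\mathfrak{sl}_2$ indexed by $I_s$.

For a polynomial $\varphi$ on $\cX$, define $\varphi_g$ by $\varphi_g(u\cdot g)=\varphi(u)$. We think of $\varphi_g$ as $\varphi$ written in the coordinates attached to $g$. Note that $\varphi_{gh}=(\varphi_g)_h$.

\subsection{The building}\label{subs-building}

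Let $\cO$ be the ring of polynomials on $N^\ZZ$, and let $\KK$ be its field of fractions. Writing $u_0=\xi\bar u_0$ with $\xi\in M^*$ and $\bar u_0\in N$ identifies $\cX$ with $M^*\times N^\ZZ$. It identifies $M\otimes\cO$ with the space of polynomials on $\cX$ that are linear in $\xi$.

Formula \eqref{eq-action} also defines an action on $N^\ZZ$, hence on $\cO$ and $\KK$, and it sends $\xi$ to $a_{-1}\dot s\,\xi$. So if we view $\varphi\in M\otimes\cO$ as a map $N^\ZZ\to M$, then
\begin{equation}\label{eq-semilinear}
\varphi_{\sigma_s}(u\cdot\sigma_s)=a_{-1}\,\dot s\,\varphi(u).
\end{equation}
Thus $\A$ acts by semilinear automorphisms on the free $\cO$-module $M\otimes\cO$, and on the $\KK$-vector space $M_\KK=M\otimes\KK$. These actions are compatible with tensor products as $r$ varies. When we need a left action, we put $gv=v_{g^{-1}}$. The following is our key result. Its proof occupies Sections~\ref{sec-degree}--\ref{sec-key}.

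\begin{thm}\label{thm-key}
Let $r\geq1$, and let $E$ be a non-zero finite-dimensional $\KK$-subspace of $(L^{\otimes r})_\KK$. Then the stabiliser of $E$ in $\A$ is contained in a spherical parabolic subgroup.
\end{thm}

Let $G$ be the group of linear automorphisms of $L_\KK$ generated by the $\exp(ce_i)$ and $\exp(cf_i)$, for $c\in\KK$. Let $\ell\subset L_\KK$ be the highest weight line. By \cite{PK,KP}, the group $G$ has a Tits system with Weyl group $\W[\tG]$. Since $\Lambda$ is regular, its Borel subgroup $B$ is the stabiliser of $\ell$. Hence the orbit $\cB=G\ell$ is the set of chambers of a building of type $\W[\tG]$. We give it the gallery metric.

The chambers at Weyl distance $w$ from $\ell$ are the lines $b\dot w\ell$, with $b\in B$. They lie in the sum of the weight spaces of weight at least $w\Lambda$. Therefore
\begin{equation}\label{eq-bounded}
\text{every bounded subset of $\cB$ spans a finite-dimensional subspace of $L_\KK$.}
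\end{equation}
An automorphism of the field $\KK$ acts on $L_\KK$. It normalises $G$, fixes $\ell$ and commutes with the $\dot r_i$, so it induces a type-preserving automorphism of $\cB$. By \eqref{eq-semilinear}, $\sigma_s$ acts as such a map composed with an element of the standard parabolic subgroup of $G$ of type $I_s$. So $\A$ acts on $\cB$, preserving types.

\begin{proof}[Proof of Theorem~\ref{thmC}, assuming Theorem~\ref{thm-key}]
By \eqref{eq-bounded}, a subgroup with a bounded orbit stabilises a non-zero finite-dimensional subspace, and Theorem~\ref{thm-key} applies.

Conversely, let $T\in\Sf$. The subgroup $\A_T$ stabilises the residue of $\ell$ of type $I_T=\bigcup_{t\in T}I_t$. The Gram matrix of $T$ is positive definite with non-positive off-diagonal entries, so it sends some positive vector $(v_t)$ to a positive vector. By \eqref{eq-PF}, the Cartan matrix of $I_T$ sends the positive vector with coordinates $\lambda_iv_t$, $i\in I_t$, to a positive vector. It is therefore of finite type \cite[Ch.~4]{Kac}, and the residue is bounded.
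\end{proof}

\section{Degree functions}\label{sec-degree}

In this section and the next, we fix a non-zero $\varphi\in M\otimes\cO$. For $n\geq0$, put
\[
\cG_n=\{g\in\A\mid \varphi_g\text{ depends only on the coordinates }u_j\text{ with }j\leq n\}.
\]
These sets increase with $n$, and their union is $\A$. We fix $n$ and write $\cG=\cG_n$.

The enveloping algebra $\cU=\cU(\fn[n])$ acts on polynomials by differentiation in the variable $u_n$. For $X\in\fn[n]$, the polynomial $Xf$ is the derivative at $\varepsilon=0$ of $f(\dots,u_n\exp(\varepsilon X),\dots)$. We write $\cU^s=\cU(\fn^s[n])$. By the Poincar\'e--Birkhoff--Witt theorem, $\cU=\cU^s\,\cU(\fn_s)=\cU(\fn_s)\,\cU^s$.

\begin{lem}\label{lem-G}
\begin{enumerate}
\item[(1)] We have $g\sigma_s\in\cG$ if and only if $g\in\cG$ and $\fn_s\varphi_g=0$.
\item[(2)] Let $T\in\Sf$. If $g,h\in\cG$ lie in the same left coset of $\A_T$, then $g\A_T^+\cap h\A_T^+$ meets $\cG$.
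\end{enumerate}
\end{lem}

\begin{proof}
In Lemma~\ref{lem-formula}, the new coordinates of index at most $n$ carry the same information as the $b_j$ with $j\leq n$ and the $a_j$ with $j<n$. So they determine the value of $\varphi_g$ if and only if $g\in\cG$ and $\fn_w\varphi_g=0$. Taking $w=\tilde s$ gives (1).

If $m_{s,t}<\infty$ and $w$ is the longest element of $\W[\tG]_{I_s\cup I_t}$, then $\fn_w$ is generated by $\fn_s$ and $\fn_t$. Hence $g\sigma_s,g\sigma_t\in\cG$ implies $g(\sigma_s\vee\sigma_t)\in\cG$.

For (2), write $g=la$ and $h=lb$ with $a,b\in\A_T^+$. We show that $l(a\vee b)\in\cG$, by induction on the length of $a\vee b$. We may assume that $a$ and $b$ are non-trivial, with first letters $\sigma_s$ and $\sigma_t$. Put $\Delta=\sigma_s\vee\sigma_t$. By (1) and the previous paragraph, $l\Delta\in\cG$. The inductive hypothesis with base point $l\sigma_s$ gives $l(a\vee\Delta)\in\cG$. With base point $l\sigma_t$, it then gives $l(a\vee\Delta\vee b)=l(a\vee b)\in\cG$.
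\end{proof}

\begin{defn}
For $g\in\cG$, let $D_g$ be the set of $\nu\in Q$ such that $X\varphi_g\neq0$ for some $X\in\cU$ of degree $\nu$. The \emph{degree function} of $g$ is
\[
F_g:V^*\to\RR,\qquad F_g(x)=\max_{\nu\in D_g}x(\nu).
\]
An element $\nu\in D_g$ is \emph{maximal at $x$} if $x(\nu)=F_g(x)$. The \emph{$x$-degree} of a homogeneous $X\in\cU$ is $x(\deg X)$.
\end{defn}

The set $D_g$ is finite, contains $0$, and has non-negative coordinates. So $F_g$ is convex and non-negative. Near $x$, it is the maximum over the degrees that are maximal at $x$. If $F_g$ is constant on a segment with $x$ in its interior, then each of these degrees is constant on the segment. In that case $F_g$ is invariant, near $x$, under translation parallel to the segment.

\begin{prop}\label{prop-F}
Suppose that $g\sigma_s\in\cG$.
\begin{enumerate}
\item[(1)] If $x(\alpha_s)\geq0$, then $F_{g\sigma_s}(sx)=F_g(x)$.
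\item[(2)] If $x(\alpha_s)\leq0$, then $F_g(sx)\leq F_g(x)$.
\item[(3)] Suppose also that $g\sigma_s\sigma_t\in\cG$, where $t\neq s$. Let $x(\alpha_s)=x(\alpha_t)=0$, and assume that $F_g$ is constant on a segment $[x-\varepsilon\alpha_s^\vee,x+\varepsilon\alpha_s^\vee]$ with $\varepsilon>0$. Then $F_g(tz)\leq F_g(z)$ for all $z$ near $x$ with $z(\alpha_t)\leq0$.
\end{enumerate}
\end{prop}

To prove this, write $u_n=b_na_n$ as in \eqref{eq-action}. For $Y\in\cU^s$, let $\partial_Y$ denote differentiation by $Y$ in the variable $b_n$, with $a_n$ fixed. For every polynomial $f$ we have
\begin{equation}\label{eq-derivatives}
Yf=\partial_{\Ad(a_n)Y}f,\qquad\qquad \dot s(Y)\,(f_{\sigma_s})=(\partial_Yf)_{\sigma_s}.
\end{equation}
Here $\Ad(a_n)^{\pm1}Y$ is $Y$ plus a combination of iterated brackets of elements $e_i$, $i\in I_s$, with $Y$. The coefficients are polynomials in $a_n$. We also need the following lemma.

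\begin{lem}\label{lem-sl2}
Let $g\in\cG$, $c\in\RR$ and $x(\alpha_t)=0$. Suppose that $X\fn_t\varphi_g=0$ for every homogeneous $X\in\cU$ of $x$-degree $c$. If $\nu\in D_g$, $x(\nu)=c$ and $z(\alpha_t)\leq0$, then $(tz)(\nu)\leq F_g(z)$.
\end{lem}

\begin{proof}
Since $\cU=\cU^t\,\cU(\fn_t)$, there is $Y\in\cU^t$ of degree $\nu$ with $Y\varphi_g\neq0$. For $i\in I_t$, put $k_i=\max(0,\langle\nu,\alpha_i\rangle)$, and let $\nu'=\nu-\sum k_i\alpha_i$. By the representation theory of $\mathfrak{sl}_2$, we have $Y=\prod_i(\ad e_i)^{k_i}Y'$ for some $Y'\in\cU^t$ of degree $\nu'$. The hypothesis gives $Y\varphi_g=\prod_ie_i^{k_i}\,Y'\varphi_g$, so $\nu'\in D_g$. Finally $\tilde t\nu\in\nu'+Q_t$, hence $(tz)(\nu)=z(\tilde t\nu)\leq z(\nu')\leq F_g(z)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-F}]
(1) Since $\fn_s\varphi_g=0$, the set $D_g$ can be computed using $\cU^s$ alone. Let $D'$ be the set of degrees of the homogeneous $Y\in\cU^s$ with $\partial_Y\varphi_g\neq0$. The first identity in \eqref{eq-derivatives} gives $D_g\subseteq D'-Q_s$ and $D'\subseteq D_g-Q_s$. The second, together with $\cU=\cU(\fn_s)\,\cU^s$, gives $\tilde sD'\subseteq D_{g\sigma_s}\subseteq\tilde sD'+Q_s$. If $x(\alpha_s)\geq0$, both $F_g(x)$ and $F_{g\sigma_s}(sx)$ are therefore equal to $\max_{\nu\in D'}x(\nu)$.

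(2) Apply Lemma~\ref{lem-sl2} with $t=s$, the zero linear form, and $c=0$.

(3) Put $c=F_g(x)$. By hypothesis, $\langle p\nu,\alpha_s\rangle=0$ for every $\nu$ maximal at $x$. Let $\cU^s_c$ be the span of the elements of $\cU^s$ of $x$-degree $c$. It is an integrable module for the copies of $\mathfrak{sl}_2$ indexed by $I_s$. Consider the linear map $\Theta(Y)=Y\varphi_g$ on $\cU_c^s$.

Let $Y\in\cU^s_c$ be homogeneous of degree $\nu$, and let $i\in I_s$. If $\Theta([e_i,Y])=e_iY\varphi_g$ were non-zero, then both $\nu$ and $\nu+\alpha_i$ would be maximal at $x$. This is impossible, because their images under $p$ cannot both be orthogonal to $\alpha_s$. So $\Theta$ vanishes on the image of each $\ad e_i$. This has two consequences.

First, $\Theta(Y)=\partial_Y\varphi_g$, by \eqref{eq-derivatives}. Second, if $\Theta$ is non-zero in degree $\nu$, then $\langle\nu,\alpha_i\rangle\leq0$ for all $i\in I_s$, and \eqref{eq-pairing} forces all these numbers to be zero. A non-trivial irreducible $\mathfrak{sl}_2$-module is spanned by the image of $e$ and a vector of negative weight. So $\Theta$ vanishes on all non-trivial irreducible summands, and hence $\Theta\circ\dot s=\Theta$.

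Now let $Y\in\cU^s_c$ and $k\in I_t$. Then $Ye_k\in\cU^s_c$, and
\[
(Ye_k\varphi_g)_{\sigma_s}=\big(\partial_{\dot s^{-1}(Ye_k)}\varphi_g\big)_{\sigma_s}=Ye_k\,\varphi_{g\sigma_s}=0,
\]
where the last equality holds because $g\sigma_s\sigma_t\in\cG$. As $\cU=\cU(\fn_s)\,\cU^s$ and $x(\alpha_s)=0$, the hypothesis of Lemma~\ref{lem-sl2} is satisfied. For $z$ near $x$, the point $tz$ is also near $x$, so $F_g(tz)=(tz)(\nu)$ for some $\nu$ maximal at $x$. The lemma gives the result.
\end{proof}

Applying Proposition~\ref{prop-F}(1) along a reduced word for $w\in\W$, we obtain
\begin{equation}\label{eq-chambers}
F_g(wx)=F_{g\ul w}(x)\qquad(g\in\cG,\ x\in C).
\end{equation}
If $n>0$, then $D_g$ does not involve $\alpha_o$. So $g\in\cG_{n-1}$ if and only if $D_g=\{0\}$, if and only if $F_g$ vanishes at some interior point of $C$. With \eqref{eq-chambers}, this gives the following for $n>0$:
\begin{equation}\label{eq-zero}
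g\ul w\in\cG_{n-1}\iff F_g=0\text{ on }wC\iff F_g\text{ vanishes at an interior point of }wC .
\end{equation}

\section{Connectedness of sublevel sets}\label{sec-connected}

\subsection{Complexity}

For $g\in\cG$, let $m(g)$ be the infimum of $F_g$ on $\Omega$.

\begin{lem}\label{lem-wo}
This infimum is attained, and the set of values of $m$ is well ordered.
\end{lem}

\begin{proof}
For a non-empty finite set $D\subset Q$ with non-negative coordinates, let $\mu(D)$ be the minimum of $\max_{\nu\in D}x(\nu)$ over $x\in\Omega\cap C$. It exists because $\Omega\cap C$ is a polyhedron and the function is non-negative and piecewise linear. If every element of $D$ is dominated coordinatewise by an element of $D'$, then $\mu(D)\leq\mu(D')$. By the lemmas of Dickson and Higman \cite{Hig}, every infinite sequence of such sets contains a pair $D,D'$ of this kind, with $D$ coming first. Hence the values of $\mu$ are well ordered. By \eqref{eq-chambers}, $m(g)=\inf_w\mu(D_{g\ul w})$, and both claims follow.
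\end{proof}

\begin{defn}
Let $\Min(g)$ be the convex set of points of $\Omega$ where $F_g=m(g)$, and let $\Min^\circ(g)$ be its relative interior. The \emph{complexity} of $g\in\cG$ is
\[
\kappa(g)=\big(m(g),\,-\dim\Min(g)\big).
\]
\end{defn}

We order complexities lexicographically, and they form a well-ordered set.

\begin{lem}\label{lem-edge}
Suppose that $g\sigma_s\in\cG$, and let $x\in\Omega$.
\begin{enumerate}
\item[(1)] If $x\in\Min(g)$ and $x(\alpha_s)\leq0$, then $sx\in\Min(g)$.
\item[(2)] If $x(\alpha_s)>0$, then $x\in\Min(g)$ if and only if $sx\in\Min(g\sigma_s)$. In that case $\kappa(g\sigma_s)=\kappa(g)$, and $s$ identifies neighbourhoods of $x$ and $sx$ in these two sets.
\item[(3)] We have $\kappa(g\sigma_s)\leq\kappa(g)$. If equality holds, then $s$ maps the affine hull of $\Min(g)$ onto that of $\Min(g\sigma_s)$, and there is $y\in\Min^\circ(g)$ with $y(\alpha_s)\geq0$ and $sy\in\Min^\circ(g\sigma_s)$.
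\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from Proposition~\ref{prop-F}(2). In (2), the convex functions $F_g$ and $F_{g\sigma_s}\circ s$ agree near $x$. A local minimum on $\Omega$ is a global one, and the dimension of a convex set can be read near any of its points.

For (3), suppose first that $\Min(g)$ is not contained in the wall $\{x(\alpha_s)=0\}$. By (1), it has a relative interior point $y$ with $y(\alpha_s)>0$, and (2) applies. Suppose now that $\Min(g)$ lies in the wall, on which $F_g=F_{g\sigma_s}$. Then $m(g\sigma_s)\leq m(g)$, and in case of equality $\Min(g)$ is the intersection of $\Min(g\sigma_s)$ with the wall. So $\kappa(g\sigma_s)\leq\kappa(g)$, with equality only if the two sets coincide.
\end{proof}

The main result of this section is the following.

\begin{prop}\label{prop-peak}
Let $\kappa_0$ be a value of $\kappa$. If two elements of $\{\kappa<\kappa_0\}$ are joined by a path in $\{\kappa\leq\kappa_0\}$, then they are joined by a path in $\{\kappa<\kappa_0\}$.
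\end{prop}

\subsection{Exits}

Write $\kappa_0=(c,-k)$. We call $g\in\cG$ \emph{low} if $\kappa(g)<\kappa_0$, and \emph{critical} if $\kappa(g)=\kappa_0$.

Let $T\in\Sf$. By Lemma~\ref{lem-G}, any two low elements of a left coset of $\A_T$ are joined to a common element by positive paths in $\cG$. By Lemma~\ref{lem-edge}(3), these paths consist of low elements. So the following definition makes sense.

\begin{defn}
Let $h$ be critical and $x\in\Min(h)$. The \emph{exit} $\ex(h,x)$ is the connected component of the set of low elements that contains the low elements of $R(h,x)$. If $R(h,x)$ has no low element, we put $\ex(h,x)=\varnothing$.
\end{defn}

\begin{lem}\label{lem-exit-edge}
Let $h$ be critical, $h\sigma_s\in\cG$, and $x\in\Min(h)$ with $x(\alpha_s)\geq0$. If $h\sigma_s$ is critical, then $\ex(h,x)=\ex(h\sigma_s,sx)$. If $h\sigma_s$ is low, then $\ex(h,x)$ is the component of $h\sigma_s$.
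\end{lem}

\begin{proof}
We have $F_{h\sigma_s}(sx)=c$ and $R(h,x)=R(h\sigma_s,sx)$, which proves the first claim.

For the second, let $g\in\cG$ and $y\in\Omega$ satisfy $F_g(y)=c$. By convexity, whether $g$ is low can be read in any neighbourhood of $y$ in $\Omega$. Namely, $g$ is low if and only if the neighbourhood contains either a point where $F_g<c$, or a convex set of dimension greater than $k$ on which $F_g\leq c$. So if $g$ is low and $y(\alpha_t)<0$, Proposition~\ref{prop-F}(1) shows that $g\sigma_t^{-1}$ is low and that $F_{g\sigma_t^{-1}}(ty)=c$. Start from $(h\sigma_s,sx)$ and repeat this move until the point lies in $C$. We obtain a path of low elements from $h\sigma_s$ to $R(h,x)$.
\end{proof}

\begin{lem}\label{lem-exit-constant}
If $h$ is critical, then $\ex(h,x)$ does not depend on $x\in\Min(h)$.
\end{lem}

\begin{proof}
We show that $\ex(h,\cdot)$ is locally constant at $x$. The proof is by induction on the cardinality of $T=T(x)$, for all critical $h$ at once.

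If $x(\alpha_s)<0$, Lemmas~\ref{lem-edge}(2) and~\ref{lem-exit-edge} allow us to replace $(h,x)$ by $(h\sigma_s^{-1},sx)$. So we may assume that $x\in C$. Let $Z$ be the subspace of $V^*$ fixed by $\W_T$. The points of $\St_T\setminus Z$ have type strictly contained in $T$, so the inductive hypothesis gives:
\begin{itemize}
\item[$(*)$] for every critical $h'$, the function $\ex(h',\cdot)$ is constant on each segment of $\Min(h')\cap\St_T$ that avoids $Z$.
\end{itemize}
For $y\in\Min(h)\cap\St_T$ we have $R(h,y)\subseteq h\A_T=R(h,x)$. So $\ex(h,y)$ is either $\varnothing$ or $\ex(h,x)$. If $\ex(h,x)\neq\varnothing$, then $h\A_T^+$ contains a low element, by Lemmas~\ref{lem-G}(2) and~\ref{lem-edge}(3). It is therefore enough to prove the following.

\medskip
\noindent\textbf{Claim.} Let $h$ be any critical element such that $ha$ is low for some $a\in\A_T^+$. Then $\ex(h,y)\neq\varnothing$ for all $y\in\Min(h)\cap\St_T$.

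\medskip
We argue by induction on the length of $a$, which is positive. Let $\sigma_s$ be the first letter of a positive word for $a$.

\emph{Case 1: $y(\alpha_s)\geq0$.} The claim follows from Lemma~\ref{lem-exit-edge}, together with the inductive hypothesis if $h\sigma_s$ is critical.

\emph{Case 2: $y(\alpha_s)<0$.} By Lemma~\ref{lem-edge}(1), the segment $[y,sy]$ lies in $\Min(h)\cap\St_T$. By Case~1, $\ex(h,sy)\neq\varnothing$. If the segment avoids $Z$, we conclude by $(*)$. Otherwise it meets $Z$ at its midpoint $x'$, so that $y=x'-\varepsilon\alpha_s^\vee$ and $sy=x'+\varepsilon\alpha_s^\vee$ for some $\varepsilon>0$.

Write the word for $a$ as $\sigma_s^ja'$, where $a'$ does not begin with $\sigma_s$, and put $h_i=h\sigma_s^i$. Suppose that $i<j$, that $h_i$ is critical and that $y\in\Min(h_i)$. Then $sy\in\Min(h_i)$ by Lemma~\ref{lem-edge}(1). So $h_{i+1}$ is critical and $y\in\Min(h_{i+1})$, by Lemma~\ref{lem-edge}(2).

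It follows that $h_j$ is critical, so $a'$ is not empty. Let $\sigma_t$ be its first letter. It also follows that $F_{h_0},\dots,F_{h_{j-1}}$ are constant on $[y,sy]$, so near $x'$ they are invariant under translation along $\alpha_s^\vee$. They agree on the wall of $s$ by Proposition~\ref{prop-F}(1). Hence they agree near $x'$.

If $m_{s,t}=2$, then $a$ has a positive word beginning with $\sigma_t$, and $y(\alpha_t)=0$. So we are in Case~1 for $t$.

If $m_{s,t}\geq3$, let $z=x'+\varepsilon'\alpha_s^\vee$ with $\varepsilon'>0$ small. Then $z\in\Min(h)$ and $z(\alpha_t)<0$. Proposition~\ref{prop-F}(3), applied to $h_{j-1}$, gives $F_h(tz)\leq c$. So $y'=tz$ lies in $\Min(h)\cap\St_T$. Modulo $Z$, the point $y'$ is a non-zero multiple of $\alpha_s^\vee+2\cos(\pi/m_{s,t})\alpha_t^\vee$. The vectors $\alpha_s^\vee$ and $\alpha_t^\vee$ are independent modulo $Z$, because $T$ is spherical. So the segments $[y,y']$ and $[y',sy]$ avoid $Z$, and we conclude by $(*)$.
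\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-peak}]
Assign to each low element its component, and to each critical element $h$ the common value of $\ex(h,\cdot)$. If $h$ is critical and $h\sigma_s\in\cG$, then $\Min(h)$ contains a point with $x(\alpha_s)\geq0$, by Lemma~\ref{lem-edge}(1). So Lemma~\ref{lem-exit-edge} shows that $h$ and $h\sigma_s$ receive the same value. The same is clear if $h$ is low. The assignment is thus constant along paths in $\{\kappa\leq\kappa_0\}$.
\end{proof}

\begin{cor}\label{cor-connected}
Let $n\geq0$ with $\cG_n\neq\varnothing$. Then $\cG_n$ is connected, and so is the set $\cP_n$ of its elements of least complexity.
\end{cor}

\begin{proof}
Suppose that two elements of $\cP_n$ are joined by a path in $\cG_n$. By Lemma~\ref{lem-wo}, we can choose the path so that its largest complexity is as small as possible. By Proposition~\ref{prop-peak}, this path lies in $\cP_n$. So it is enough to prove that $\cG_n$ is connected.

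Every path in $\A$ lies in some $\cG_n$. It therefore suffices to show, for $n>0$, that two elements of $\cG_{n-1}$ joined in $\cG_n$ are joined in $\cG_{n-1}$. In $\cG_n$, these two elements have the least possible complexity $(0,-\dim V)$. So they are joined by a path on which every $F_g$ vanishes on a non-empty open subset of $\Omega$.

For $g$ on this path, the set $Z_g=\{g\ul w\mid w\in\W\}\cap\cG_{n-1}$ is non-empty by \eqref{eq-zero}. It is also connected. Indeed, if $F_g$ vanishes on $wC$ and $w'C$, then it vanishes along a generic segment between them. The chambers met by this segment form a gallery, which gives a path in $Z_g$ by \eqref{eq-zero}.

Let $\{g,g\sigma_s\}$ be an edge of the path. By Proposition~\ref{prop-F}(2), $F_g$ vanishes on a chamber $wC$ on which $x(\alpha_s)\geq0$. Then $g\ul w=g\sigma_s\,\ul{sw}$ lies in $Z_g\cap Z_{g\sigma_s}$. So the union of the $Z_g$ is a connected subset of $\cG_{n-1}$, and it contains both endpoints.
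\end{proof}

\section{Proof of Theorem~\ref{thm-key}}\label{sec-key}

Let $E\subset(L^{\otimes r'})_\KK$ have finite dimension $k\geq1$, and let $H$ be a subgroup of $\A$ that stabilises $E$. Put $r=kr'$ and $M=L^{\otimes r}$. Then $\bigwedge^kE$ is a line in $M_\KK$. The ring $\cO$ is a polynomial ring over $\QQ$, so this line is spanned by an element $\varphi\in M\otimes\cO$ with coprime coefficients, which is unique up to $\QQ^\times$. The action of $\A$ preserves coprimality, so $\varphi_h\in\QQ^\times\varphi$ for all $h\in H$.

We apply the previous two sections to $\varphi$. The \emph{depth} of $E$ is the least $n\geq0$ such that $\cG_n\neq\varnothing$. Theorem~\ref{thm-key} follows, by induction on depth, from the next two propositions.

\begin{prop}\label{prop-descent}
If $E$ has positive depth, then $H$ stabilises a non-zero finite-dimensional subspace of $M_\KK$ of smaller depth.
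\end{prop}

\begin{prop}\label{prop-bottom}
If $E$ has depth $0$, then $H$ is contained in a spherical parabolic subgroup.
\end{prop}

In both proofs, $n$ is the depth of $E$ and $\cP=\cP_n$. We write $c$ for the common value of $m$ on $\cP$. The set $\cP$ is connected by Corollary~\ref{cor-connected}. It is invariant under left multiplication by $H$, and $F_{hg}=F_g$ for $h\in H$.

We fix $g_0\in\cP$ and $x_0\in\Min^\circ(g_0)\cap C$ such that every wall through $x_0$ contains $\Min(g_0)$. To find such a pair, take any $g\in\cP$ and a generic point of $\Min^\circ(g)$, and move the point into $C$ using Lemma~\ref{lem-edge}(2). We put $T=T(x_0)$, which is spherical.

\subsection{Lowering the depth}

Assume that $n>0$. For $x\in\Omega$, let $\fn(x)$ be the sum of the $\fg_\beta$ with $\beta>0$ and $x(\beta)>0$. For $g\in\cG$, define the space of \emph{leading coefficients}
\[
E(g,x)=\mathrm{span}_\KK\{X\varphi_g\mid X\in\cU(\fn(x))\text{ homogeneous of $x$-degree }F_g(x)\}\subset M_\KK .
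\]
It is finite-dimensional. It is also non-zero. Indeed, by the Poincar\'e--Birkhoff--Witt theorem, there is a product $X'X$ of homogeneous elements, of $x$-degree $F_g(x)$, with $X'X\varphi_g\neq0$, where $X\in\cU(\fn(x))$ and $X'$ has non-positive $x$-degree. Then $X\varphi_g\neq0$, and $X$ must have $x$-degree $F_g(x)$.

\begin{lem}\label{lem-leading}
\begin{enumerate}
\item[(1)] If $g\sigma_s\in\cG$ and $x(\alpha_s)\geq0$, then $E(g\sigma_s,sx)=E(g,x)_{\sigma_s}$.
\item[(2)] The space $E(g,x)$ does not depend on $x\in\Min^\circ(g)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\fn'=\fn(x)\cap\fn^s[n]$. This subalgebra is stable under $\ad\fn_s$, and $\fn(sx)=\dot s(\fn')$. Since $\fn_s\varphi_g=0$, the space $E(g,x)$ is spanned by the $Y\varphi_g$, where $Y\in\cU(\fn')$ has $x$-degree $F_g(x)$.

The operators $\Ad(a_n)^{\pm1}$ preserve $\cU(\fn')$ and do not decrease the $x$-degree. As seen in the proof of Proposition~\ref{prop-F}(1), $Y\varphi_g=\partial_Y\varphi_g=0$ when $Y$ has $x$-degree greater than $F_g(x)$. So, by the first identity in \eqref{eq-derivatives}, $E(g,x)$ is also spanned by the $\partial_Y\varphi_g$ with $Y\in\cU(\fn')$ of $x$-degree $F_g(x)$. The second identity now gives the result.

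(2) The same elements of $D_g$ are maximal at all points of $\Min^\circ(g)$. It suffices to compare $x\in\Min^\circ(g)$ with a nearby $y\in\Min^\circ(g)$. Write $x=wx_1$ with $x_1\in C$, and take $y\in w\St_{T(x)}$.

If $\beta$ is a root of $\fg$ with $x(\beta)\neq0$, then $y(\beta)$ has the same sign as $x(\beta)$. To see this, reduce to $w=1$. Then $\beta$ has a non-zero coefficient outside $I_{T(x)}$, and the reflections $\tilde t$, $t\in T(x)$, change neither this coefficient nor, therefore, the sign of the root. So $\fn(y)=\mathfrak m\oplus\fn(x)$, where $\mathfrak m$ is the sum of the $\fg_\beta$ with $\beta>0$ and $x(\beta)=0<y(\beta)$. In particular, $E(g,x)\subseteq E(g,y)$.

Conversely, let $X'\in\cU(\mathfrak m)$ and $X\in\cU(\fn(x))$ be homogeneous. Suppose that $X'X\varphi_g\neq0$ and that $\deg(X'X)$ is maximal at $y$. This degree is then maximal at $x$. As $X'$ has $x$-degree $0$, the degree of $X$ is maximal at $x$, hence at $y$. So $X'$ has $y$-degree $0$ and is a scalar, and $X'X\varphi_g\in E(g,x)$.
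\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-descent}]
For $g\in\cP$, let $E(g)$ be the common value of $E(g,x)$ for $x\in\Min^\circ(g)$. By Lemmas~\ref{lem-edge}(3) and~\ref{lem-leading}, we have $E(g\sigma_s)=E(g)_{\sigma_s}$ along every edge of $\cP$. Since $\cP$ is connected, there is a subspace $E'$ with $E'_g=E(g)$ for all $g\in\cP$. For $h\in H$ we have $\varphi_{hg}\in\QQ^\times\varphi_g$, so $E'_{hg}=E'_g$. Thus $H$ stabilises $E'$.

Let $\psi=X\varphi_{g_0}$ be one of the non-zero vectors spanning $E(g_0,x_0)$. It lies in $M\otimes\cO$ and depends only on the $u_j$ with $j\leq n$. Since $X$ has $x_0$-degree $F_{g_0}(x_0)$, every element of $\cU$ of positive $x_0$-degree kills $\psi$. So the degrees of the non-zero derivatives of $\psi$ are supported on $I_T$.

Let $w$ be the longest element of $\W_T$. The $\alpha_t$ with $t\in T$ are non-positive on $wC$, so the degree function of $\psi$ vanishes on $wC$. By \eqref{eq-zero}, applied to $\psi$, the vector $\psi_{\ul w}$ depends only on the $u_j$ with $j\leq n-1$.

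Hence $E'_{g_0\ul w}$ has a basis of polynomial vectors in these variables. The wedge product of this basis involves no other variables, and this remains true after dividing by the greatest common divisor of its coefficients. So $E'$ has depth at most $n-1$.
\end{proof}

\subsection{Subspaces of depth zero}

Assume that $n=0$. We call $d\in V$ a \emph{support vector} of $g\in\cP$ if:
\begin{itemize}
\item $y(d)\geq c$ for all $y\in\Omega$, with equality on $\Min(g)$;
\item $d$ is fixed by every reflection of $\W$ that fixes $\Min(g)$ pointwise.
\end{itemize}
Let $d$ be a support vector of $g$. If $x\in\Min(g)$ and $x(\alpha_s)>0$, then the inequality $c\leq(sx)(d)=c-x(\alpha_s)\langle d,\alpha_s\rangle$ shows that $\langle d,\alpha_s\rangle\leq0$. If $\Min(g)$ lies in the wall of $s$, then $\langle d,\alpha_s\rangle=0$. Two facts follow.
\begin{itemize}
\item[(a)] Every support vector of $g_0$ is antidominant. The same holds for $hg_0$ when $h\in H$, since $\Min(hg_0)=\Min(g_0)$.
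\item[(b)] Let $g,g\sigma_s\in\cP$. By Lemma~\ref{lem-edge}(3), $d$ is a support vector of $g$ if and only if $sd$ is a support vector of $g\sigma_s$. In that case $\langle d,\alpha_s\rangle\leq0$, by Lemma~\ref{lem-edge}(1).
\end{itemize}

\begin{lem}\label{lem-support}
There is a support vector $d$ of $g_0$ such that $J=\{s\in S\mid\langle d,\alpha_s\rangle=0\}$ is spherical.
\end{lem}

\begin{proof}
Write $D=D_{g_0}$. The convex set $\{(y(\nu))_{\nu\in D}\mid y\in\Omega\}$ is disjoint from $(-\infty,c)^D$. Separating these two sets, we find a convex combination $d'$ of the $p\nu$, $\nu\in D$, such that $y(d')\geq c$ on $\Omega$. Equality holds on $\Min(g_0)$, so only degrees that are maximal at $x_0$ occur in $d'$.

Each such degree has a positive coefficient on $\alpha_o$. Indeed, suppose that $X\in\cU(\fn)$ is homogeneous and $X\varphi_{g_0}\neq0$. This polynomial is linear in $\xi\in M^*$, so $\eta X\varphi_{g_0}\neq0$ for some homogeneous $\eta\in M^\vee$. Since $x_0(\deg\eta)\geq r\,x_0(\alpha_o)>0$, the degree of $X$ is not maximal at $x_0$.

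The group $\W_T$ fixes $\Min(g_0)$ pointwise and contains every reflection that does so. Hence the average $d$ of the $\W_T$-orbit of $d'$ is a support vector. It has the form $d=b\,\alpha_o+v$, with $b>0$ and $v$ in the span of the $\alpha_s$. The coordinates of $v$ are non-negative, because $y(d)$ is bounded below on $\Omega\cap C$.

If $J$ were not spherical, \eqref{eq-nonspherical} would give a non-zero $z\in\cK$ supported on $J$. Then $0=\langle d,z\rangle=b\langle\alpha_o,z\rangle+\langle v,z\rangle<0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-bottom}]
For $d\in V$, put $x_d=-\langle d,\cdot\rangle\in V^*$. Take $d$ and $J$ as in Lemma~\ref{lem-support}. By (a), the point $x_d$ lies in $C$, and its type is $J$.

Let $h\in H$, and join $g_0$ to $hg_0$ by a path in $\cP$. Using (b), transport $d$ along this path. We obtain at each vertex $g$ a support vector $d(g)\in\W d$. By (b) and Lemma~\ref{lem-coset}, the coset $R(g,x_{d(g)})$ is constant along the path. At the last vertex, $x_{d(hg_0)}$ lies in $C$ by (a), and it lies in the orbit of $x_d$. So it equals $x_d$. Hence $g_0\A_J=hg_0\A_J$, that is, $h\in g_0\A_Jg_0^{-1}$.
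\end{proof}

This completes the proofs of Theorems~\ref{thm-key} and~\ref{thmC}.

\section{Asymptotic dimension}\label{sec-asdim}

\subsection{Reduction to spherical parabolic subgroups}

The building $\cB$ is not locally finite, so the sets appearing in (D3) are not determined by the stabilisers of chambers. The following lemma controls them using the stabilisers of subspaces.

\begin{lem}\label{lem-subspaces}
Let a finitely generated group $G$ act on a vector space by semilinear automorphisms. Suppose that the stabiliser of every non-zero finite-dimensional subspace has asymptotic dimension at most $d$. Then, for every line $\ell$ and every finite-dimensional subspace $E$, the set
\[
Y(E)=\{g\in G\mid g^{-1}\ell\subseteq E\}
\]
has asymptotic dimension at most $d$ for the word metric of $G$.
\end{lem}

\begin{proof}
We use induction on $\dim E$. The set $Y(0)$ is empty, so let $E\neq0$. Given $R>0$, let $Y_R$ be the union of the sets $Y(E\cap hE)$, over the finitely many $h\in G$ of length at most $R$ with $hE\neq E$. By induction and (D2), $\asdim Y_R\leq d$.

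Partition $Y(E)$ into its intersections $X_\alpha$ with the left cosets of $\Stab(E)$. Each of them is isometric to a subset of $\Stab(E)$. Suppose that $g$ and $gh$ lie in $Y(E)$, with $h$ of length at most $R$. Then $g^{-1}\ell\subseteq E\cap hE$, so either $g\in Y_R$ or $h\in\Stab(E)$. The sets $X_\alpha\setminus Y_R$ are therefore pairwise more than $R$ apart, and (D2) applies.
\end{proof}

\begin{thm}\label{thm-reduction}
For every Coxeter graph $\Gamma$,
\[
\asdim\A[\Gamma]\leq\asdim\W[\tG]+\max_{T\in\Sf}\asdim\A_T .
\]
\end{thm}

\begin{proof}
Let $d$ be the maximum on the right. By Theorem~\ref{thm-key}, Lemma~\ref{lem-subspaces} applies to the action of $\A$ on $L_\KK$. Let $\ell$ be the base chamber of $\cB$. By \eqref{eq-bounded}, the ball of radius $R$ around $\ell$ spans a finite-dimensional subspace $E$. The set of $g$ that move $\ell$ by at most $R$ is contained in $Y(E)$, so it has asymptotic dimension at most $d$. We conclude by (D3) and (D5).
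\end{proof}

\subsection{The spherical case}

The next statement is a quick consequence of the work of Krammer and of Cohen and Wales, and may be known to experts.

\begin{prop}\label{prop-spherical}
Artin groups of spherical type have finite asymptotic dimension.
\end{prop}

\begin{proof}
Such a group is a direct product of irreducible ones, and each of these embeds in an Artin group of type $A$, $D$ or $E$ \cite{Cri}. So let $\A$ be of one of these three types.

We use the Lawrence--Krammer representation $\pi:\A\to\mathrm{GL}_N(\ZZ[q^{\pm1},t^{\pm1}])$. It has the following property; see \cite[Theorem~6.1]{Kra} for type $A$ and \cite[Section~5]{CW} in general. If $\pi(g)=\sum_{i=k}^{h}P_it^i$ with $P_k\neq0$ and $P_h\neq0$, then the word length of $g$, with respect to the finite set of divisors of the Garside element, is $\max(h-k,h,-k)$.

Let $v$ be the valuation of $\QQ(q)(t)$ at $t=0$ or at $t=\infty$. The group $\mathrm{GL}_N(\QQ(q)(t))$ acts on the Bruhat--Tits building $\cB_v$, and it acts on $\ZZ$ through $v\circ\det$. If a matrix moves the base point of $\cB_v\times\ZZ$ by a bounded amount, then the valuations of its elementary divisors are bounded, so the valuations of its entries are bounded below.

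Let $\A$ act on the product of the two spaces $\cB_v\times\ZZ$. For the elements $g$ that move the base point by at most $R$, the integer $k$ is bounded below and $h$ is bounded above. So there are finitely many such elements, and we conclude by (D3) and (D5).
\end{proof}

Theorem~\ref{thm-reduction}, Proposition~\ref{prop-spherical} and (D5) give the first half of Theorem~\ref{thmA}.

\begin{cor}\label{cor-artin}
For every Coxeter graph $\Gamma$, the group $\A[\Gamma]$ has finite asymptotic dimension.
\end{cor}

\subsection{Virtual Artin groups}

The vertices of $\hG$ are the roots $w\alpha_s$, for $w\in\W$ and $s\in S$. For each edge $\{s,t\}$ of $\Gamma$ and each $w\in\W$, there is an edge $\{w\alpha_s,w\alpha_t\}$ with label $m_{s,t}$. By \cite[Proposition~2.1 and Theorem~2.3]{BPT}, we have $\VA[\Gamma]\cong\A[\hG]\rtimes\W[\Gamma]$. Since $\hG$ is usually infinite, we need a bound that is uniform over its finite subgraphs.

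\begin{lem}\label{lem-cliques}
The graph $\hG$ contains only finitely many isomorphism types of labelled cliques.
\end{lem}

\begin{proof}
Let $\Xi$ be the finite set of the numbers $\langle\alpha_s,\alpha_t\rangle$, where $\{s,t\}$ is an edge of $\Gamma$. It does not contain $2$. Given a clique $\beta_1,\dots,\beta_k$, consider the polynomials $f_i(v)=\prod_{\xi\in\Xi}(\langle v,\beta_i\rangle-\xi)$ on $V$. We have $f_i(\beta_j)=0$ if and only if $i\neq j$, so the $f_i$ are linearly independent. Their degree is at most $|\Xi|$, so $k$ is bounded. Finally, only finitely many labels occur.
\end{proof}

\begin{thm}\label{thm-virtual}
For every Coxeter graph $\Gamma$, the group $\VA[\Gamma]$ has finite asymptotic dimension.
\end{thm}

\begin{proof}
By Lemma~\ref{lem-cliques} and Corollary~\ref{cor-artin}, there is an integer $d$ that bounds $\asdim\A[X]$ for all cliques $X$ of $\hG$. We claim that $\asdim\A[X]\leq d+k$ for every finite full subgraph $X$ of $\hG$ whose cliques have at most $k$ vertices. The argument is the one of \cite{Dra,Tse}, by induction on the number of vertices of $X$.

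There is nothing to prove if $X$ is a clique. Otherwise, choose a vertex $v$ whose star is not all of $X$. Then
\[
\A[X]=\A[\mathrm{st}(v)]*_{\A[\mathrm{lk}(v)]}\A[X\setminus\{v\}].
\]
The three graphs on the right are smaller than $X$, and the cliques of $\mathrm{lk}(v)$ have at most $k-1$ vertices. The claim follows from (D4).

By Lemma~\ref{lem-cliques}, a single $k$ works for all $X$. So $\asdim\A[\hG]\leq d+k$ by (D1). Using (D1) again, together with (D5), we get $\asdim\VA[\Gamma]\leq d+k+\asdim\W[\Gamma]<\infty$.
\end{proof}

\begin{rmk}
Our bounds are not expected to be sharp. Both $\A[\Gamma]$ and $\VA[\Gamma]$ contain a free abelian subgroup of rank $\max_{T\in\Sf}|T|$ (see \cite{GM}), so this number is a lower bound for their asymptotic dimension. We do not know whether it is always attained.
\end{rmk}

\end{document}
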